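# Isomorphisms and finite automorphism groups of absolute Galois groups of p-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for an isomorphism between Galois groups of extensions of p-adic fields containing all roots of unity to lift to the absolute Galois groups. It holds for every p and uses no presentation of these groups. As a consequence we complete the classification of p-adic fields with isomorphic absolute Galois groups, begun by Jarden and Ritter. We also determine the image of Aut(G_k) in Aut(k^×), and show that every finite group of order prime to p embeds in Out(G_k). If [k:ℚ_p] < p, no other finite group does.

## 1. Introduction

Fix a prime p and an algebraic closure of ℚ_p. Let k, k′ be finite extensions of ℚ_p in it, of degrees d, d′, with absolute Galois groups G_k, G_{k′}. Put k₀ = k ∩ ℚ_p^{ab}.

For number fields, the Neukirch–Uchida theorem describes all isomorphisms of absolute Galois groups. Its p-adic analogue is false. This leaves two basic questions: when are G_k and G_{k′} isomorphic, and what are the isomorphisms?

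### Previously known results

*Classification.* Jarden and Ritter [JR] proved that G_k ≅ G_{k′} implies d = d′ and k₀ = k′₀. They proved the converse when k contains μ_p (μ₄ if p = 2). For odd p this hypothesis is unnecessary [R, J]. The underlying structure theory [K, JW, D] covers odd p, and p = 2 when k(√−1)/k is unramified. To my knowledge, the converse has remained open for the other dyadic fields.

*Automorphisms.* For odd p, Wingberg [W] proved a lifting theorem for automorphisms modulo the first terms of a descending central series of wild inertia. Automorphisms of G_k act on k^× and preserve the norm [HN]. Kondo [Ko1] used mapping class groups to study the image of this action. Extending work of Hoshi and Nishio, Kondo [Ko2] showed that some automorphism destroys the Hodge–Tate property of a Lubin–Tate character, provided k/ℚ_p is nontrivial and Galois, and either p is odd or √−1 ∈ k.

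*Finite subgroups.* Let p be odd, d ≥ 3 and m = ⌊(d−1)/2⌋. Nishio [N] embedded the subgroups of (ℤ/2)^m ⋊ S_m of order prime to p in Aut(G_k). It follows that for these fields some finite subgroup of Out(G_k) is not *quasi-geometric*: its preimage in Aut(G_k) is not the absolute Galois group of a mixed-characteristic local field.

### New results

All statements below hold for every p and every k. Write μ_∞ for the group of all roots of unity and μ for its p-primary part. A Galois extension M/k containing μ_∞ has a *fundamental class*

$$c_{M/k}: H^2(\mathrm{Gal}(M/k),\mu)\longrightarrow H^2(G_k,\mu)\xrightarrow{\ \mathrm{inv}\ }\mathbb Q_p/\mathbb Z_p .$$

**Theorem A.** Let M/k and M′/k′ be Galois extensions containing μ_∞. An isomorphism β: Gal(M/k) → Gal(M′/k′) lifts to an isomorphism G_k → G_{k′} if and only if the following conditions hold:

1. d = d′;
2. g and β(g) act in the same way on μ_∞, for all g;
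3. c_{M/k} ∘ β\* = u·c_{M′/k′} for some u ∈ ℤ_p^×.

**Theorem B.** G_k ≅ G_{k′} if and only if d = d′ and k₀ = k′₀.

The new case is p = 2 with k(√−1)/k ramified. For example, all quartic extensions of ℚ₂ without a quadratic subfield have isomorphic absolute Galois groups.

Let ( , )_k be the Hilbert symbol with values in μ ∩ k.

**Theorem C.** A topological isomorphism θ: k^× → k′^× is induced, through local reciprocity, by an isomorphism G_k → G_{k′} if and only if, for all x, y ∈ k^×,

$$N_{k'/\mathbb Q_p}(\theta x)=N_{k/\mathbb Q_p}(x)\qquad\text{and}\qquad(\theta x,\theta y)_{k'}=\theta\big((x,y)_k\big).$$

Corollary 8 uses this to determine all p-adic characters that stay Hodge–Tate under every automorphism of G_k.

**Theorem D.**

1. Every finite group of order prime to p embeds in Aut(G_k) and in Out(G_k).
2. Every finite p-subgroup of Out(G_k) embeds in GL_{d−1}(ℚ_p).

In particular, if d < p, a finite group embeds in Out(G_k) if and only if its order is prime to p.

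This classifies, up to isomorphism, the finite subgroups of Out(G_{ℚ_p}) for every p. The bound d < p is sharp, as the unramified extension of degree p shows. Since absolute Galois groups of p-adic fields are torsion-free, part (1) gives non-quasi-geometric finite subgroups for every k.

### Method and credit

We count the solutions of an embedding problem that have a prescribed fundamental class. Duality reduces the count to a single quadratic Gauss sum, which we evaluate.

Tracking fundamental classes of surjections is an idea from the topology of surfaces and 3-manifolds [DT, SW]. Quadratic forms on H¹ attached to Heisenberg groups appear in [PR]. For odd p, the isotropic subspace in §4 is the one familiar from Demuškin formations [K, JW]. I also recall that Roe and Turturean used surjection counts and Gauss sums in work on a presentation of G_{ℚ₂}; no result of that work is used here.

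## 2. Conventions

Homomorphisms and cochains are continuous. Put G = G_k and **e**(t) = exp(2πit) for t ∈ ℚ_p/ℤ_p. For a finite 𝔽_p[G]-module A, put A^∨ = Hom(A, 𝔽_p) and A\* = Hom(A, μ_p).

We use local class field theory, Tate duality, and the Euler characteristic formula

$$|H^1(G,A)|=|A|^d\,|H^0(G,A)|\,|H^2(G,A)|.$$

The group G is topologically finitely generated, torsion-free and centre-free. For these facts see [NSW, Chapters VII and XII].

Wild inertia acts trivially on simple 𝔽_p[G]-modules, because it is a normal pro-p subgroup. We use the following fact repeatedly.

**Lemma 1.** Let Γ be the group of a finite tame Galois extension of k, and S a nontrivial simple 𝔽_p[Γ]-module. Then all Tate cohomology groups Ĥ^i(Γ, S) vanish.

*Proof.* The inertia subgroup has order prime to p and cyclic quotient. So Γ has a normal subgroup Γ₀ of order prime to p and of p-power index. It acts nontrivially on S, so its invariants and coinvariants on S vanish. Apply Hochschild–Serre in cohomology and homology. ∎

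## 3. Extensions by a simple module

Let R be a profinite group acting on μ and on a finite 𝔽_p-vector space A. Let x: A ⋊ R → A be the projection, which is a 1-cocycle.

**Lemma 2.** Every class in H²(A ⋊ R, μ) that vanishes on both A and R equals x ∪ η for a unique η ∈ H¹(R, A\*).

*Proof.* On classes vanishing on A, Hochschild–Serre gives an edge map to H¹(R, A\*). Its kernel consists of classes inflated from R, so it is injective on classes that also vanish on R. The class x ∪ η vanishes on A and R, and its edge image is ±η, with a fixed sign. ∎

The *commutator form* of a 2-cocycle c on A is c(a,a′) − c(a′,a). Since μ is divisible, this identifies H²(A, μ) with the group Alt(A, μ_p) of alternating forms. With coefficients μ_p there is instead a natural exact sequence

$$0\to A^*\to H^2(A,\mu_p)\to \mathrm{Alt}(A,\mu_p)\to0 .$$

Now let A be a simple 𝔽_p[G]-module with a nonzero equivariant alternating form b: A × A → μ_p. Then b is nondegenerate, so A ≅ A\* and dim A ≥ 2. Let Γ be the image of G in Aut(A) × Aut(μ_p).

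**Lemma 3.** There is a unique ω_b ∈ H²(A ⋊ Γ, μ_p) that vanishes on Γ and has commutator form b on A.

*Proof.* By Lemma 1, H^i(Γ, A\*) = 0 for all i. So b has a unique Γ-invariant lift to H²(A, μ_p). By the same vanishing, Hochschild–Serre for the split extension gives H²(A ⋊ Γ, μ_p) = H²(Γ, μ_p) ⊕ H²(A, μ_p)^Γ. ∎

A cocycle z ∈ Z¹(G, A) defines a homomorphism G → A ⋊ Γ. Let q_b(z) ∈ (1/p)ℤ/ℤ be the invariant of the pullback of ω_b. It depends only on the class of z, since cohomologous cocycles give A-conjugate homomorphisms. For b = 0 we put ω_b = 0 and q_b = 0.

**Lemma 4.** Let ρ: G → Q be a surjection through which G acts on μ. Let 1 → A → E → Q → 1 be an extension with A a simple 𝔽_p[Q]-module. Let ω ∈ H²(E, μ) have commutator form b on A. Then there is η ∈ H¹(E, A\*) with the following properties.

(a) η(a′)(a) = b(a,a′) for a, a′ ∈ A.

(b) For every lift φ: G → E of ρ and every z ∈ Z¹(G, A),

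$$\mathrm{inv}\,(z\varphi)^*\omega=\mathrm{inv}\,\varphi^*\omega+q_b(z)+\mathrm{inv}(z\cup\varphi^*\eta).\tag{1}$$

(c) If η = 0, then ω is inflated from Q.

*Proof.* The form b is Q-equivariant. Consider the homomorphisms m, pr: A ⋊ E → E given by m(a,g) = ag and pr(a,g) = g. The class m\*ω − pr\*ω − ω_b vanishes on A and on E. By Lemma 2,

$$m^*\omega=\mathrm{pr}^*\omega+\omega_b+x\cup\eta$$

for some η. Evaluating commutator forms on the commuting elements (a,1) and (0,a′) gives (a). Pulling back along (z,φ) gives (b).

If η = 0, then b = 0, so ω vanishes on A and m\*ω = pr\*ω. The map m is a morphism of extensions, equal to the identity on A and lying over E → Q. Hence the edge image of ω in H¹(Q, A\*) inflates to the edge image of pr\*ω in H¹(E, A\*), which is zero. Inflation is injective on H¹, and (c) follows. ∎

Suppose b ≠ 0, and apply this proof to E = A ⋊ G and ω = ω_b. The displayed identity shows that η vanishes on G, so (a) gives η = b(·, x). Formula (1) becomes

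$$q_b(z+z')=q_b(z)+q_b(z')+\mathrm{inv}\,b(z\cup z').\tag{2}$$

The last term is a perfect pairing on H¹(G, A), by Tate duality.

## 4. The Gauss sum

**Proposition 5.** Let A be simple and b ≠ 0 as above. Then

$$\sum_{z\in H^1(G,A)}\mathbf e(q_b(z))=\varepsilon\,|A|^{d/2},$$

where ε = (−1)^d if p = 2 and A is unramified, and ε = 1 otherwise.

Call the sum γ. We have |H¹(G, A)| = |A|^d, so (2) gives |γ| = |A|^{d/2}. It remains to find the phase.

### 4.1. The case p = 2, A unramified

Here Γ is a nontrivial cyclic group of odd order. It spans a field 𝔽 ⊂ End(A), over which A has dimension one. The adjoint involution of b inverts Γ, so it restricts to a nontrivial involution of 𝔽.

Put r = |A|^{1/2}. The r+1 elements of 𝔽 of norm one commute with Γ and preserve b. By Lemma 3 they preserve ω_b, hence q_b. They act freely on H¹(G, A) ∖ {0}, so γ ≡ 1 mod (r+1). Since γ = ±r^d and r+1 ≥ 3, we get γ = (−r)^d.

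### 4.2. A subspace of half the dimension

In the remaining cases we find a subspace Λ ⊂ H¹(G, A) of half the dimension on which q_b vanishes. By (2), such a Λ is its own orthogonal. Each coset of Λ other than Λ then contributes 0 to γ, so γ = |Λ|, as required.

Write Γ = Gal(L/k), so that L/k is tame and μ_p ⊂ L. Let e be the absolute ramification index of L, and put e\* = pe/(p−1), an integer divisible by p. Let V = L^×/L^{×p}, and let V^i be the image of 1 + 𝔪_L^i. We use the following classical facts ([FV, Chapter I, §5], [Da]).

- V/V¹ and V^{e\*} have dimension one, and V^{e\*+1} = 0.
- For 0 < i < e\*, the quotient V^i/V^{i+1} is 𝔪_L^i/𝔪_L^{i+1} if p ∤ i, and is 0 otherwise.
- For the mod p Hilbert symbol, (V^i)^⊥ = V^{e\*+1−i} when 1 ≤ i ≤ e\*.

Each 𝔪_L^i/𝔪_L^{i+1} is a projective 𝔽_p[Γ]-module. Indeed, a Sylow p-subgroup of Γ is the group of an unramified extension, and the normal basis theorem applies. With Lemma 1 for the one-dimensional pieces, we obtain

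$$\hat H^j(\Gamma,\,Y\otimes A^\vee)=0\quad\text{for all } j\tag{3}$$

whenever Y is a graded piece of V, and hence whenever Y is a quotient of two terms of the filtration.

Lemma 1, Kummer theory and the isomorphism A ≅ μ_p ⊗ A^∨ give

$$H^1(G,A)=H^1(G_L,A)^\Gamma=(V\otimes A^\vee)^\Gamma .$$

Put W = V^{⌊e\*/2⌋+1} and Λ = (W ⊗ A^∨)^Γ. Then W ⊂ W^⊥ = V^{⌈e\*/2⌉}.

If p is odd, then W = W^⊥, since e\*/2 is either not an integer or divisible by p. If p = 2, then W is the image of 1 + 2𝔪_L, and W^⊥/W is 0 or 2𝒪_L/2𝔪_L. Inertia acts trivially on this quotient. It has no nonzero invariants on A^∨, since A is simple and ramified. In both cases ((W^⊥/W) ⊗ A^∨)^Γ = 0.

The module (V/W^⊥) ⊗ A^∨ is the linear dual of W ⊗ A^∨. By (3), the invariants and coinvariants of the latter have the same dimension. So ((V/W^⊥) ⊗ A^∨)^Γ has dimension dim Λ. Taking invariants is exact along the filtration, again by (3). Therefore dim H¹(G, A) = 2 dim Λ.

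### 4.3. Vanishing on Λ for odd p

By Lemma 3, ω_b = ½ b(x ∪ x). By (3), every z ∈ Λ is cor_{L/k}(y) for some y ∈ W ⊗ A^∨. Since W ⊂ W^⊥, we get b(z ∪ z) = cor b(y ∪ res z) = 0.

### 4.4. Vanishing on Λ for p = 2, A ramified

We first make one explicit computation.

**Lemma 6.** Let L/F be an unramified quadratic extension of dyadic fields, and let a ∈ 1 + 2𝔪_L. The real permutation representation of G_F attached to the quartic étale F-algebra L[X]/(X²−a) has second Stiefel–Whitney class w₂ = 0 in H²(G_F, 𝔽₂).

*Proof.* Write symbols additively. If an étale algebra has trace form ⟨a₁,…,a_r⟩, Serre's formula [S2, Théorème 1] says that its permutation representation satisfies

$$w_2=\sum_{i<j}(a_i,a_j)+(2,\,a_1\cdots a_r).$$

Write L = F(√δ) with δ a unit. Put t = Tr_{L/F}(a) and n = N_{L/F}(a). Then v = t/2 and n are units.

The trace form is Tr_{L/F}(2y² + 2az²) ≅ ⟨1, δ, v, vδn⟩. The element δ pairs trivially with units, and (2,−1) = 0. Hence

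$$w_2=(v,-n)+(2,n)=(t,-n).$$

Now 1 − t + n = N_{L/F}(1−a) ∈ 4𝔪_F. Thus (1−t)/(−n) lies in 1 + 4𝔪_F and is a square. So w₂ = (t, 1−t) = 0. ∎

Return to Γ = Gal(L/k), which now acts faithfully on A. Let C be a Sylow 2-subgroup and K = L^C. Then [K:k] is odd and L/K is unramified.

We claim that A is free over 𝔽₂[C]. Let T ⊂ Γ be the cyclic inertia subgroup. Its centralizer is normal, and is abelian because Γ/T is cyclic. A normal 2-subgroup acts trivially on A, so this centralizer has odd order. Hence C acts faithfully on T. Every subgroup of T is normal in Γ, so every character of T occurring in A over an algebraic closure of 𝔽₂ is faithful. Thus C permutes the T-eigenspaces freely, which proves the claim.

Choose a basis of A^∨ that C permutes freely. The space H²(A, 𝔽₂)^C = Sym²(A^∨)^C is spanned by orbit sums of monomials λλ′ in this basis. There are two kinds.

(i) The monomial has trivial stabilizer. Its orbit sum is the restriction to A of cor_A^{A⋊C}(λ ∪ λ′).

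(ii) The stabilizer is generated by an involution s, and λ′ = sλ. Then (λ,λ′) defines a homomorphism A ⋊ ⟨s⟩ → 𝔽₂ ≀ ⟨s⟩ ⊂ S₄. The class w₂ of this permutation representation restricts to λλ′ on A. So the orbit sum is the restriction of cor_{A⋊⟨s⟩}^{A⋊C}(w₂).

Since H¹(C, A^∨) = 0, the group H²(A ⋊ C, 𝔽₂) is spanned by these corestrictions and by classes inflated from C.

Let z ∈ Λ, and pull back along the resulting map G_K → A ⋊ C. Classes from C vanish, because L/K is unramified. Pullback commutes with the corestrictions above, because G_K surjects onto C. Each λ∘z restricts on G_L to the Kummer character of some a ∈ 1 + 2𝔪_L.

The classes (i) therefore vanish, because W ⊂ W^⊥. In (ii), the pulled-back permutation action corresponds to the algebra L[X]/(X²−a) over L^{⟨s⟩}, so these classes vanish by Lemma 6.

In particular the pullback of ω_b vanishes on G_K. Since [K:k] is odd, q_b(z) = 0. This proves Proposition 5. ∎

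The value of the sum is rational. It is therefore unchanged if inv is multiplied by an element of ℤ_p^×.

## 5. Proof of Theorem A

Put G′ = G_{k′}.

**Necessity.** We have d + 1 = dim H¹(G, ℚ_p), which gives (1). By duality, μ_n is the only G-module that is cyclic of order n and has H² of order n. This gives (2). An isomorphism G → G′ then induces an automorphism of ℚ_p/ℤ_p on H²(·, μ), which gives (3).

**Sufficiency.** Put inv′ = u·inv_{k′}. Call two surjections ρ: G → Q and ρ′: G′ → Q *matched* if both of the following hold:

- G and G′ act on μ_∞ through one and the same action of Q;
- inv∘ρ\* = inv′∘ρ′\* on H²(Q, μ).

Denote this common map by c. The two inertia groups have the same image in Q, namely the kernel of the action on the roots of unity of order prime to p.

**Proposition 7.** Suppose that d = d′ and that ρ, ρ′ are matched. Let E be an extension of Q by a simple 𝔽_p[Q]-module A. For every surjective lift G → E of ρ there is a surjective lift G′ → E of ρ′ matched with it.

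*Proof.* Let 𝓛 and 𝓛′ be the sets of all lifts of ρ and ρ′, and let ξ ∈ H²(Q, A) be the class of E. By duality, ρ\*ξ = 0 if and only if c(λ_\*ξ) = 0 for every λ ∈ Hom_Q(A, μ). So 𝓛 is nonempty if and only if 𝓛′ is. Assume they are nonempty. They are torsors under Z¹(G, A) and Z¹(G′, A), and both groups have order |A|^{d+1}|Hom_Q(A, μ)|.

For φ ∈ 𝓛 put c_φ = inv∘φ\*, and for φ′ ∈ 𝓛′ put c_{φ′} = inv′∘φ′\*. We claim that, for every ω ∈ H²(E, μ),

$$\sum_{\varphi\in\mathcal L}\mathbf e(c_\varphi(\omega))=\sum_{\varphi'\in\mathcal L'}\mathbf e(c_{\varphi'}(\omega)).\tag{4}$$

Take b and η from Lemma 4. By construction they depend only on the extension E and on ω. There are three cases.

*Case η = 0.* Then ω is inflated from some ω₀ ∈ H²(Q, μ). Both sums equal |𝓛|·**e**(c(ω₀)).

*Case η ≠ 0, b = 0.* By Lemma 4(a), η is inflated from a nonzero class of H¹(Q, A\*). This class stays nonzero on G and on G′. By (1) and Tate duality, both sums vanish.

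*Case b ≠ 0.* Identify A\* with A by means of b. Then η is represented by a cocycle E → A that is the identity on A. Its zero set is a closed complement to A. We obtain a section s: Q → E with s\*η = 0. Apply (1) with φ = sρ. By Proposition 5, the left side of (4) is

$$\mathbf e(c(s^*\omega))\cdot|A|\cdot\varepsilon|A|^{d/2},$$

where |A| counts the coboundaries. The right side is given by the same formula. The signs ε agree, because d = d′ and the inertia images agree.

This proves (4). Distinct characters of H²(E, μ) are linearly independent. So each homomorphism H²(E, μ) → ℚ_p/ℤ_p occurs equally often among the c_φ and among the c_{φ′}.

Since A is simple, the non-surjective lifts are exactly the maps sρ and sρ′, where s runs through the homomorphic sections of E → Q. Both have class c∘s\*. After removing them, each homomorphism still occurs equally often on the two sides. The proposition follows. ∎

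We now reduce to the case where M and M′ contain the maximal tame extensions k^{tr} and k′^{tr}. By condition (2), k and k′ have the same residue degree f, and β preserves inertia and the Frobenius coset. It also preserves wild inertia, the unique Sylow p-subgroup of inertia. So it induces an isomorphism β^t of the tame quotients of Gal(M/k) and Gal(M′/k′).

Write

$$\mathrm{Gal}(k^{tr}/k)=\langle\tau\rangle\rtimes\langle\sigma\rangle\cong\Big(\prod_{\ell\ne p}\mathbb Z_\ell\Big)\rtimes\hat{\mathbb Z},\qquad \sigma\tau\sigma^{-1}=\tau^{p^f}.$$

In Gal(k′^{tr}/k′), choose a Frobenius lift σ′ over β^t(σ) and a generator τ′ of inertia over β^t(τ). This is possible because generators lift along surjections of procyclic groups. Then σ ↦ σ′, τ ↦ τ′ is an isomorphism lifting β^t.

Taking the fibre product with β, we lift β to an isomorphism Gal(Mk^{tr}/k) → Gal(M′k′^{tr}/k′). The kernel of Gal(Mk^{tr}/k) → Gal(M/k) has order prime to p and acts trivially on μ. So H²(·, μ) is unchanged, and conditions (1)–(3) persist.

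We may thus assume that we have matched surjections ρ, ρ′ with pro-p kernels. Choose closed normal subgroups

$$\ker\rho=N_0\supset N_1\supset N_2\supset\cdots$$

of G with trivial intersection, such that each N_i/N_{i+1} is zero or a simple 𝔽_p[G]-module. Such a chain is obtained by intersecting ker ρ with a countable basis of open normal subgroups and refining.

By Proposition 7 and induction, ρ′ lifts to compatible surjections G′ → G/N_i, each matched with the projection G → G/N_i. In the limit we get a surjection G′ → G over Q. By symmetry there is also a surjection G → G′. A surjective endomorphism of a finitely generated profinite group is injective, so both maps are isomorphisms. ∎

## 6. Proofs of Theorems B and C

**Proof of Theorem B.** By the local Kronecker–Weber theorem, the image of G_k in Aut(μ_∞) is Gal(ℚ_p^{ab}/k₀). Necessity therefore follows from conditions (1) and (2) of Theorem A.

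Conversely, suppose d = d′ and k₀ = k′₀. Take M = k(μ_∞) and M′ = k′(μ_∞). Both Galois groups are identified with Gal(ℚ_p^{ab}/k₀); let β be the identity. Restriction multiplies Brauer invariants by the degree, so

$$c_{M/k}=[k:k_0]\,c_{\mathbb Q_p^{ab}/k_0}=[k':k_0]\,c_{\mathbb Q_p^{ab}/k_0}=c_{M'/k'} .$$

Theorem A applies. ∎

**Proof of Theorem C.** Let β: Z → Z′ be the completion of θ, where Z = G_k^{ab} and Z′ = G_{k′}^{ab}. We apply Theorem A to β. Condition (1) holds because k^× ≅ k′^×. Condition (2) is equivalent to the norm condition, by functoriality of reciprocity. Assume it holds. Then k and k′ contain the same group μ_w of p-power roots of unity. Let ζ generate it, and write θ(ζ) = ζ^v.

Let χ be the p-adic cyclotomic character. As Z is abelian, every χ(g) − 1 kills H²(Z, μ). These elements generate wℤ_p, so H²(Z, μ_w) → H²(Z, μ) is onto.

The pro-p part of Z is ℤ/w × ℤ_p^{d+1}. By the Künneth formula, H²(Z, μ_w) is generated by the classes

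$$\partial\psi\cup\zeta,\qquad \psi\cup\psi'\cup\zeta\qquad(\psi,\psi'\in\mathrm{Hom}(Z,\mathbb Z/w)),$$

where ∂ is the Bockstein map. The same holds for Z′.

The first class has invariant ψ(ζ)/w. Some ψ has ψ(ζ) = 1, so on these classes condition (3) says exactly that u ≡ v mod w.

Write (x,y)_k = ζ^{h(x,y)}, where h is a perfect pairing on k^×/k^{×w}, and define h′ likewise. Up to a universal sign, w times the invariant of the second class is the value at (ψ,ψ′) of the pairing dual to h. On these classes, condition (3) therefore says that h′(θx,θy) = u·h(x,y).

So (3) holds for some u if and only if (θx,θy)_{k′} = (x,y)_k^v = θ((x,y)_k) for all x, y. ∎

Through the logarithm, Aut(G_k) acts on the ℚ_p-vector space k ≅ 𝒪_k^× ⊗ ℚ.

**Corollary 8.**

(a) The image of Aut(G_k) in GL_{ℚ_p}(k) is an open subgroup of the stabilizer of the linear form Tr = Tr_{k/ℚ_p}.

(b) Let ψ: G_k → F^× be a character, with F/ℚ_p finite. Then ψ∘α is Hodge–Tate for every α ∈ Aut(G_k) if and only if ψ agrees with an integer power of χ on an open subgroup of inertia.

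*Proof.* (a) The image stabilizes Tr, by the norm condition. Write k^× = ϖ^ℤ × (μ_∞ ∩ k) × U, with ϖ a uniformizer and U ≅ ℤ_p^d. Given a homomorphism j: U → U ∩ ker N_{k/ℚ_p}, let θ be y ↦ y·j(y)^{pw} on U and the identity on the other two factors.

This θ preserves the norm, fixes μ_w, and is the identity modulo w-th powers. By Theorem C it comes from Aut(G_k). These maps fill a neighbourhood of 1 in the stabilizer.

(b) Let dψ be the ℚ_p-linear map on k obtained by differentiating ψ on the units. By [S1, Chapter III, Appendix], ψ is Hodge–Tate if and only if dψ is an integer combination of the embeddings of k.

If every ψ∘α is Hodge–Tate, the orbit of dψ is countable. By (a), dψ must vanish on ker Tr. So dψ is a multiple of Tr, and the multiple is an integer by linear independence of the embeddings. This proves one direction. The converse holds because automorphisms preserve χ and inertia. ∎

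## 7. Proof of Theorem D

### 7.1. Groups of order prime to p

As in [N], we lift a finite group through a pro-p kernel by the Schur–Zassenhaus theorem.

**Lemma 9.** Let N be a closed normal pro-p subgroup of G. The automorphisms of G that induce the identity on G/N, and on H¹(G, S) for every simple 𝔽_p[G]-module S, form a pro-p group.

*Proof.* They form a closed subgroup of the profinite group Aut(G). Suppose it contains α ≠ 1 generating a pro-ℓ group, with ℓ ≠ p. Let J ⊂ N be the closed normal subgroup generated by all g⁻¹α(g). It is nontrivial and pro-p, so there is an equivariant surjection h from J onto a simple module S.

In the exact sequence

$$H^1(G,S)\to \mathrm{Hom}_G(J,S)\to H^2(G/J,S),$$

α acts trivially on the outer terms. So α^p, and hence α, acts trivially on the middle term. Thus α acts on G/ker h, trivially on the subgroup S and on the quotient G/J. Again α^p, and hence α, is trivial on G/ker h. This contradicts the definition of J. ∎

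*A suitable module.* Let f be the residue degree of k, and r an odd prime not dividing f(p−1). Let ℓ be a prime divisor of (p^r−1)/(p−1). If ℓ divided p−1, it would divide r, which is excluded. So p has order r modulo ℓ.

Let A = 𝔽_{p^r}. With σ, τ as in §5, let τ act by a primitive ℓ-th root of unity and σ by y ↦ y^{p^f}. Then A is simple, End_G(A) = 𝔽_p, and n := dim H¹(G, A) = rd. Since r is odd, −1 is not a power of p modulo ℓ. Comparing the eigenvalues of τ shows that A ≇ A\*.

*A suitable quotient.* Put Q = Gal(k^{tr}(μ_∞)/k) = G/N. Let N₁ ⊂ N be the common kernel on N of all 1-cocycles of G with values in simple modules not isomorphic to A or A\*. Put R = G/N₁.

The inertia subgroup of Q is abelian. Its Sylow ℓ-subgroup is normal in Q and has no nonzero invariants on A or A\*. So H¹(Q, A) = H¹(Q, A\*) = 0. Also N/N₁ embeds in a product of simple modules other than A and A\*, so it has neither as a quotient. Hence

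$$H^1(R,A)=H^1(R,A^*)=0.$$

Choose cocycles z₁,…,z_n representing a basis of H¹(G, A). Their restrictions to N₁ are linearly independent. As End_G(A) = 𝔽_p, they define a surjection

$$G\to E=A^n\rtimes R.$$

We have H¹(R, A\*) = 0, and Alt(Aⁿ, μ_p)^R = 0 because A ≇ A\*. So every class in H²(E, μ) is inflated from R. The group GL_n(𝔽_p) acts on E and trivially on R. By Theorem A, each of its elements lifts to an automorphism of G.

*Conclusion.* Let 𝒜 be the group of automorphisms of G inducing the identity on R. We have shown that 𝒜 → GL(H¹(G, A)) is onto.

An element of the kernel acts trivially on H¹(G, S) for every simple S ≇ A\*, by the definition of R. In particular it acts trivially on H²(G, μ_p), which is spanned by cup products from H¹(G, 𝔽_p) and H¹(G, μ_p). By duality it also acts trivially on H¹(G, A\*). So the kernel is pro-p, by Lemma 9.

By the profinite Schur–Zassenhaus theorem, every subgroup of GL_n(𝔽_p) of order prime to p lifts isomorphically to 𝒜. Since n = rd can be arbitrarily large, every finite group of order prime to p occurs. Finite subgroups of Aut(G) inject into Out(G), because Inn(G) ≅ G is torsion-free. This proves (1).

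### 7.2. Groups of p-power order

We use two published theorems on a profinite group Π.

- **Serre [S3].** If Π has no element of order p, it has the same p-cohomological dimension as its open subgroups.
- **Henn [H].** Suppose H\*(Π, 𝔽_p) is a finitely generated algebra. Then, in all sufficiently large degrees, restriction to the centralizers of the nontrivial elementary abelian p-subgroups is jointly injective.

We show that no element of order p in Out(G) acts trivially on H¹(G, ℚ_p). Suppose one does. Let Π ⊂ Aut(G) be the preimage of the group it generates. Then Π contains G = Inn(G) with index p.

*Step 1: Π has an element of order p.* Otherwise cd_p Π = 2, by Serre's theorem. By Shapiro's lemma, the 𝔽_p-Euler characteristic of G is p times that of Π. These Euler characteristics can also be computed with ℚ_p-coefficients. But H²(G, ℚ_p) = 0, so our assumption gives H\*(Π, ℚ_p) = H\*(G, ℚ_p). Hence −d = −pd, which is absurd.

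So Π = G ⋊ ⟨α⟩ with α of order p.

*Step 2: two integral classes.* Put T = ℤ_p if μ_p ⊂ k, and T = ℤ_p(1) otherwise. Since α preserves χ, we can make T a Π-module on which α acts trivially. We claim that there are x ∈ H¹(Π, ℤ_p) and y ∈ H¹(Π, T) whose cup product is nonzero in H²(G, T/p).

Suppose μ_p ⊂ k. The image of H¹(G, ℤ_p) is a hyperplane in H¹(G, 𝔽_p), a space of dimension d+2 ≥ 3. So it is not totally isotropic for the cup product. All classes in H¹(G, ℤ_p) are α-invariant and extend to Π, which proves the claim.

Suppose μ_p ⊄ k, so that p is odd. Take for x a surjective unramified character, and for y the Kummer class of a uniformizer. The element α acts trivially on H²(G, T) ≅ ℤ_p. By duality it acts trivially on H¹(G, ℚ_p(1)), hence on the torsion-free group H¹(G, T). Since T^G = 0, the class y extends to Π. So does x, and the claim follows.

*Step 3: a large centralizer.* Put H = G_{k(μ_p)} and Π₁ = H ⋊ ⟨α⟩. Let ξ ∈ H²(Π₁, 𝔽_p) be the reduction of x ∪ y. It restricts to a generator of H²(H, 𝔽_p). Let ν generate H²(⟨α⟩, 𝔽_p).

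The Hochschild–Serre spectral sequence of Π₁ → ⟨α⟩ has only rows 0, 1 and 2, and its E₂-term is finitely generated over 𝔽_p[ν]. So H\*(Π₁, 𝔽_p) is a finitely generated algebra. No differential enters the top row, so ξν^j ≠ 0 for all j.

By Henn's theorem, ξ is nonzero on the centralizer of some nontrivial elementary abelian p-subgroup. As H is torsion-free, this subgroup is ⟨s⟩ with s of order p. Its centralizer is ⟨s⟩ × C, where C = C_H(s). The element s acts trivially on T, and Hom(⟨s⟩, ℤ_p) = 0. So the restrictions of x and y to ⟨s⟩ × C are inflated from C. Hence H²(C, 𝔽_p) ≠ 0.

*Step 4: contradiction.* A closed subgroup of G of index divisible by p^∞ has p-cohomological dimension at most 1 [NSW, (7.1.8)]. So the p-part of [G:C] is finite, and C meets the wild inertia group P in an open subgroup. Thus s fixes P ∩ G_L pointwise for all sufficiently large finite Galois extensions L/k.

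Since P ∩ G_L is normal in G, every element g⁻¹s(g) centralizes it. Such an element acts trivially on the image 1 + 𝔪_L of P ∩ G_L in G_L^{ab}, and hence on L. As L is arbitrarily large, s is the identity. This is a contradiction.

Thus every finite p-subgroup of Out(G) acts faithfully on the (d+1)-dimensional space H¹(G, ℚ_p). It fixes pointwise the plane spanned by the unramified character and log χ. By Maschke's theorem it acts faithfully on the quotient, of dimension d−1. This proves (2).

Finally, GL_{d−1}(ℚ_p) has an element of order p only if d−1 ≥ p−1. This gives the last assertion of Theorem D. ∎
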